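\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb, enumitem, mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red,urlcolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand\br{\mathbb{R}}
\newcommand\bz{\mathbb{Z}}
\newcommand\bt{\mathbb{T}}
\newcommand\ag{\mathfrak a}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\m{\mathfrak m}
\newcommand\n{\mathfrak n}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cR{\mathcal R}
\newcommand\ve{\varepsilon}
\newcommand\SO{\mathrm{SO}}
\newcommand\SU{\mathrm{SU}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\Spin{\mathrm{Spin}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\<{\langle}
\renewcommand\>{\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[An obstruction to positive curvature on symmetric spaces]{An obstruction of infinite order to positive curvature on symmetric spaces of higher rank}
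\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generalised Hopf conjecture says that a compact symmetric space of rank at least two has no metric of positive sectional curvature. It fails for $S^2\times S^2$, where such metrics have recently been obtained by perturbation, even arbitrarily close to the symmetric one. We prove that the perturbative version of the conjecture holds, to all orders, for every compact simply connected symmetric space whose root system has no component of type $C_r$ or $BC_r$, $r\ge 1$. This includes $\SU(n)$ and $\SU(n)/\SO(n)$ with $n \ge 3$, and the real Grassmannians of rank at least three. In particular, on these spaces the symmetric metric has no analytic deformation to positive curvature.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

A Riemannian metric $g$ on a closed manifold $M$ is \emph{positively curved} if the number
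\[
  \kappa(g)=\min\nolimits_{\sigma}\sec_g(\sigma)
\]
is positive, where $\sigma$ runs over all tangent $2$-planes. A \emph{deformation} of a metric $g_0$ with $\kappa(g_0)=0$ is a smooth family of metrics $g_t$ passing through $g_0$ at $t=0$. We call it \emph{positive of finite order} if $\kappa(g_t)\ge t^N$ for some $N$ and all small $t>0$. These are the deformations whose positivity can be detected from a Taylor expansion in $t$.

The basic examples of metrics with $\kappa=0$ are the compact symmetric spaces of rank at least two. Hopf conjectured that $S^2\times S^2$ has no positively curved metric, and the \emph{generalised Hopf conjecture} extends this statement to all of these spaces; see~\cite{Zil2} for the background, and~\cite{Ken} for results under symmetry assumptions. Its perturbative version, which goes back to Berger~\cite{Ber} in the case of products, is the following question: \emph{can a symmetric metric of higher rank be deformed to positive curvature, analytically or at some finite order?}

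At the first order the answer is negative. This was shown in~\cite{Ber} for products, and by Strake~\cite{Str} for every metric having a totally geodesic flat $2$-torus. Variations of higher order were studied by Bourguignon, Deschamps and Sentenac~\cite{BDS}, whose obstruction applies to products without Killing fields. On a symmetric space, the Killing fields give many nontrivial deformations with $\kappa(g_t)\ge0$. These are the Cheeger deformations, whose initial velocities are decomposable quadratic Killing tensors, and which can make flat planes positive at the third order. M\"uter proved that iterating them never removes all the flat planes (see~\cite{Zil1}).

Recently it turned out that general deformations can do more. Brendle and Hung~\cite{BH} disproved Hopf's conjecture by a third order perturbation of a Cheeger deformation of $S^2\times S^2$, and positively curved metrics on $S^2\times S^3$ and $S^3\times S^3$ followed~\cite{GFL1,GFL2}. Burago and Qiu~\cite{BQ} showed that the product of two unit spheres $S^2$ is itself a $C^\infty$-limit of positively curved metrics, whereas near certain other product metrics on $S^2\times S^2$, all nonnegatively curved metrics are products. To our knowledge, the above question has not been answered for any simply connected irreducible symmetric space of higher rank.

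We answer it in the negative for all simply connected spaces whose root system has no component of type $C_r$ or $BC_r$, $r \ge 1$. No symmetry is imposed on the perturbed metric.

\begin{theorem}\label{t:est}
Let $(M,g_0)$ be a compact, simply connected symmetric space such that none of its irreducible factors is a space of rank one, a Hermitian symmetric space, a quaternionic Grassmannian or a group $\Sp(n)$. Then for every $N\ge1$ there exist $k\ge2$ and $\ve>0$ such that every smooth metric $g$ with $\|g-g_0\|_{C^k}<\ve$ satisfies
\[
  \kappa(g)\le \|g-g_0\|_{C^k}^N .
\]
\end{theorem}

\begin{theorem}\label{t:an}
Let $(M,g_0)$ be as in Theorem~\ref{t:est}. Then no deformation of $g_0$ is positive of finite order. Moreover, let $g_t$ be a family of metrics through $g_0$, with $t$ in a neighbourhood of $0\in\br^d$, which is real analytic jointly in $t$ and in the point of $M$. Then for all $t$ sufficiently close to $0$, the metric $g_t$ is not positively curved.
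\end{theorem}

The irreducible spaces covered by these theorems are the following:
\begin{itemize}
\item $\SU(n)$, $\SU(n)/\SO(n)$ and $\SU(2n)/\Sp(n)$ with $n\ge3$;
\item $\Spin(n)$ with $n\ge7$, and $\SO(p+q)/(\SO(p)\times\SO(q))$ with $p,q\ge3$;
\item the five exceptional groups, and all the other exceptional spaces except for the Cayley plane and the two Hermitian ones.
\end{itemize}
Note that Theorem~\ref{t:est} does not say that a whole neighbourhood of $g_0$ is free of positively curved metrics: it leaves room for metrics whose minimal curvature is positive but smaller than any power of the distance to $g_0$. We do not decide whether those exist, and we make no claim about the excluded spaces of higher rank.

Our starting point is the idea by which Nguyen and Nikolayevsky~\cite{NN} classify quadratic Killing tensors on the real Grassmannians and on $\mathrm{SL}(n)/\SO(n)$. Such a tensor is encoded by a $4$-linear form which vanishes whenever one argument commutes with two others~\cite[Lemma~3]{MNN}, and they show that this vanishing forces the form to factor through the Lie bracket. We apply this idea, along one maximal flat, to the curvature tensor of the perturbed metric. The vanishing on commuting triples then comes from the inequality $\sec\ge0$ in place of the Killing equation.

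\section{Preliminaries}
\label{s:prel}

\subsection{Symmetric spaces}
\label{ss:ss}

For the facts in this subsection see~\cite[Chapters~V, VII and~X]{Hel}. Let $M=G/H$ be as in Theorem~\ref{t:est}, with $G$ the identity component of its isometry group, and let $\g=\h\oplus\m$ be the Cartan decomposition. We write $\<\cdot,\cdot\>$ and $|\cdot|$ for the inner product and the norm which $g_0$ induces on $\m$. Our sign convention is $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$, so that the curvature tensor of $g_0$ is $R_0(X,Y)Z=-[[X,Y],Z]$.

Fix a maximal abelian subspace $\ag\subset\m$, of dimension $r\ge2$, and a system $\Sigma^+\subset\ag^*$ of positive restricted roots. We have an orthogonal decomposition $\m=\m_0\oplus\bigoplus_{\alpha\in\Sigma^+}\m_\alpha$ with $\m_0=\ag$, and we denote by $\nu^0$ and $\nu^\alpha$ the components of $\nu\in\m$. For each $\alpha\in\Sigma^+$ there is a subspace $\h_\alpha\subset\h$ and a complex structure $j_\alpha$ on $\m_\alpha\oplus\h_\alpha$ interchanging the summands, such that $\ad Z=\alpha(Z)j_\alpha$ on $\m_\alpha\oplus\h_\alpha$ for all $Z\in\ag$. We put $\n=\bigoplus_{\alpha\in\Sigma^+}(\m_\alpha\oplus\h_\alpha)$. For $Z,Z'\in\ag$ we have $R_0(Z,Z')=0$ and
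\begin{equation}\label{eq:R0}
  R_0(\nu,Z)Z'=\alpha(Z)\alpha(Z')\,\nu, \qquad \nu\in\m_\alpha,\quad \alpha\in\Sigma^+\cup\{0\}.
\end{equation}

The subgroup $A=\exp\ag$ is a torus, and $L=A\cap H$ is finite. Define the lattices
\[
  \Gamma=\{\theta\in\ag : \exp\theta\in L\},\qquad \Gamma^*=\{\xi\in\ag^* : \xi(\Gamma)\subset2\pi\bz\},
\]
and let $\int_\bt$ denote the mean value over $\bt=\ag/\Gamma$. For $\theta\in\Gamma$ the map $\Ad(\exp\theta)$ preserves $\m$. Hence $2\alpha\in\Gamma^*$, and this map acts on $\m_\alpha$ as the scalar $e^{i\alpha(\theta)}=\pm1$. Apart from the inequality $r\ge2$, the assumption on the factors of $M$ will be used only through the following fact.

\begin{lemma}\label{l:odd}
For every $\alpha\in\Sigma^+$, the elements of $\alpha+\Gamma^*$ proportional to $\alpha$ are the odd multiples of $\alpha$. In particular, $0\notin\alpha+\Gamma^*$.
\end{lemma}
\begin{proof}
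As $M$ is simply connected, $\Gamma$ is generated by the vectors dual to $2\pi\gamma/|\gamma|^2$, $\gamma\in\Sigma^+$ \cite[Chapter~VII, Theorem~8.5]{Hel}. So $\tau\alpha\in\Gamma^*$ if and only if $\tau n_\gamma\in2\bz$ for all roots $\gamma$, where $n_\gamma=2\<\alpha,\gamma\>/|\gamma|^2$. Since $n_\alpha=2$, it suffices to find a root $\gamma$ with $n_\gamma$ odd.

The irreducible spaces excluded in Theorem~\ref{t:est} are exactly those with root system $C_r$ or $BC_r$, $r\ge1$, where $C_1=A_1$ and $C_2=B_2$ \cite[Chapter~X]{Hel}. Thus our root system is reduced, and using the Weyl group we may assume that $\alpha$ is simple. In a connected Dynkin diagram other than $C_r$, every vertex $\alpha$ has a neighbour $\gamma$ with $n_\gamma\in\{-1,-3\}$.
\end{proof}

\subsection{Fourier series}
\label{ss:fourier}

We call a smooth function $w:\ag\to\m$ \emph{twisted} if $w(\theta+\theta')=\Ad(\exp(-\theta'))w(\theta)$ for all $\theta'\in\Gamma$. Its components have Fourier expansions
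\[
  w^\alpha(\theta)=\sum\nolimits_{\xi\in\alpha+\Gamma^*}w^\alpha_\xi\, e^{i\xi(\theta)},\qquad \alpha\in\Sigma^+\cup\{0\},
\]
with all frequencies $\xi$ in the lattice $\frac12\Gamma^*$. By a \emph{multiplier} we mean an operator which multiplies $w^\alpha_\xi$ by a number growing at most polynomially in $\xi$. Multipliers are continuous in the $C^\infty$-topology, also on functions depending smoothly on parameters.

\begin{lemma}\label{l:dioph}
There exist a basis $X,Y_2,\dots,Y_r$ for $\ag$ and $\ve_0>0$ such that for all $Y\in\{Y_2,\dots,Y_r\}$, $\alpha\in\Sigma^+$ and $\xi\in\frac12\Gamma^*$,
\begin{align}
  |\xi(X)|&\ge\ve_0|\xi|^{-r-1} &&\text{if } \xi\ne0, \label{eq:d1}\\
  |\alpha(X)\xi(Y)-\xi(X)\alpha(Y)|&\ge\ve_0|\xi|^{-r-1} &&\text{if } \xi\notin\br\alpha. \label{eq:d2}
\end{align}
\end{lemma}
\begin{proof}
The series $\sum_{\xi\ne0}|\xi|^{-r-1}$ converges, so by the Borel--Cantelli lemma almost every $X$ satisfies~\eqref{eq:d1} for some $\ve_0$. Fix such an $X$; then $\alpha(X)\ne0$. The linear map $\xi\mapsto\alpha(X)\xi-\xi(X)\alpha$ has kernel $\br\alpha$. As this line is spanned by a lattice vector, the images of the lattice points outside it are bounded away from zero. The same argument now gives~\eqref{eq:d2} for almost every $Y$, after decreasing $\ve_0$.
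\end{proof}

We fix this basis from now on. The Jacobi operator $J=\partial_X^2+R_0(\cdot,X)X$ multiplies $w^\alpha_\xi$ by $(\alpha-\xi)(X)\cdot(\alpha+\xi)(X)$. Its kernel $\cR$ consists of the terms with $\xi=\pm\alpha$, which we call \emph{resonant}. We have $\cR=\ag\oplus\cR_1$, where the constants $\ag$ correspond to $\alpha=0$, and $\cR_1$ to $\alpha\in\Sigma^+$. Let $\Pi_0$ and $\Pi_1$ be the $L^2$-orthogonal projections to $\ag$ and to $\cR_1$, and let $\Pi=\Pi_0+\Pi_1$. By~\eqref{eq:d1}, the restriction of $J$ to $\ker\Pi$ has an inverse $J^{-1}$ which is a multiplier. Likewise, $\partial_X$ is inverted by a multiplier on functions with no terms of frequency zero.

The resonant functions are the restrictions of Killing fields to the flat. Namely, for $\zeta\in\ag\oplus\n$ put $K_\zeta(\theta)=(\Ad(\exp(-\theta))\zeta)_\m$. From $\ad Z=\alpha(Z)j_\alpha$ we see that the map $\zeta\mapsto K_\zeta$ is the identity on $\ag$ and maps $\n$ isomorphically onto $\cR_1$.

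\subsection{Orders of smallness}
\label{ss:orders}

We will work with a sequence of positive numbers $\delta=\delta_n\to0$ and with objects depending on $n$. The index $n$ is suppressed and is always assumed to be large. The letter $C$ denotes constants which do not depend on $n$ and are uniform on compact sets, and $\phi\lesssim\psi$ means $\phi\le C\psi$ pointwise. For a sequence of smooth functions $\phi$ we write
\begin{itemize}
\item $\phi=O(\delta^\ell)$, if $\delta^{-\ell}\phi$ \emph{and each of its derivatives} are bounded on every compact set as $n\to\infty$;
\item $\phi\prec\delta^\ell$, if $\phi=O(\delta^{\ell'})$ for every $\ell'<\ell$.
\end{itemize}
Both relations are preserved by differentiation and by multipliers. The following standard interpolation fact allows us to differentiate pointwise inequalities.

\begin{lemma}\label{l:interp}
Suppose that $\phi=O(1)$ and that $\int_K|\phi|\lesssim\delta^{\ell'}$ for every compact set $K$ and every $\ell'<\ell$. Then $\phi\prec\delta^\ell$.
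\end{lemma}
\begin{proof}
Multiply $\phi$ by a cut-off function in a chart. The Fourier transform of the product is bounded by $C\delta^{\ell'}$ and, for every $m$, by $C(1+|\xi|)^{-m}$. Hence it is bounded by $C\delta^{(1-\ve)\ell'}(1+|\xi|)^{-\ve m}$ for every $\ve\in(0,1)$. Take $\ve$ small and then $m$ large.
\end{proof}

We will also use the elementary fact that for a function $\phi$ on $\br$,
\begin{equation}\label{eq:glaeser}
  \phi\ge0 \ \text{ and } \ |\phi''|\le\Lambda \quad\text{imply}\quad (\phi')^2\le2\Lambda\phi .
\end{equation}

\subsection{Scheme of the proofs}
\label{ss:scheme}

Both theorems will be deduced from the following statement, which gives $r-1$ almost flat planes with a common direction.

\begin{proposition}\label{p:main}
Let $g=g_0+O(\delta)$ be a sequence of metrics on $M$ with $\sec_g\ge0$, and let $N\ge1$ be an integer. Then at some point of $M$ there are $g$-orthonormal vectors $e_1,\dots,e_r$ such that $\sec_g(e_1,e_j)\lesssim\delta^N$ for $j=2,\dots,r$.
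\end{proposition}

The proof is a second variation argument in the spirit of Synge~\cite{Syn}, with a shortest closed geodesic replaced by a torus filled with approximate geodesics. In Proposition~\ref{p:torus} we find this torus by a Lyapunov--Schmidt reduction of finite order, minimising the averaged action of Percival~\cite{Per}. As in Mather's theory~\cite{Mat}, we subtract a linear function of the frequency vector and minimise over this vector as well. In Proposition~\ref{p:move} we move the torus along a field $V$ close to $Y_j$.

Essentially, the second derivative of the action is the mean value of $|\beta|^2-s$. Here $\beta$ is the derivative of $V$ along the approximate geodesics, and $s$ is the curvature we want to estimate. So the task is to control $\beta$ by $s$. In Proposition~\ref{p:curv} we show that the relevant components of the curvature tensor factor through the Lie bracket, up to a small error. Together with the second Bianchi identity, this confines the frequencies of $\beta^\alpha$ to the line $\br\alpha$. By Lemma~\ref{l:odd}, the lowest nonresonant frequency on that line is $3\alpha$, which is high enough for $s$ to dominate. Each application of this argument improves the estimate for $s$ by the factor $\delta^{1/2}$, and we conclude by induction.

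\section{Tori filled with approximate geodesics}
\label{s:tori}

We fix $g$ and $N$ as in Proposition~\ref{p:main}, and denote by $\nabla$ and $R$ the Levi-Civita connection and the curvature tensor of $g$. The sign of the curvature plays no role in this section.

\subsection{The torus of least action}
\label{ss:torus}

We regard $\zeta\in\g$ as a left-invariant vector field on $G$ and write $\partial_\zeta$ for the derivative along it. A \emph{section} is a smooth map $w:G\to\m$ such that $w(xl)=\Ad(l^{-1})w(x)$ for $l\in L$. For every $x \in G$, the function $\theta\mapsto w(x\exp\theta)$ is twisted. Multipliers commute with translations, and so they act on sections, coset by coset.

A section $w$ defines the map
\[
  U:G\to M,\qquad U(x)=x\exp(w(x))H,
\]
which is right $L$-invariant. Thus every $x\in G$ gives a torus $\bt\ni\theta\mapsto U(x\exp\theta)$; for $w=0$ these are the maximal flats of $g_0$. We identify $T_{U(x)}M$ with $\m$ by the differential of the isometry $x\exp w(x)$ of $g_0$. Then $L$-invariant vector fields along $U$ become sections. If $w=O(\delta)$, then under this identification
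\begin{equation}\label{eq:frame}
\begin{gathered}
  dU(\zeta)=\zeta_\m+O(\delta),\qquad \nabla_\zeta=\partial_\zeta+\ad\zeta_\h+O(\delta),\\
  g=\<\cdot,\cdot\>+O(\delta),\qquad R=R_0+O(\delta),
\end{gathered}
\end{equation}
because these formulas are exact for $g=g_0$ and $w=0$.

Given $w$ and a vector $\omega\in\ag$, put $T=dU(\omega)$ and $a=\nabla_\omega T$. Define the right $A$-invariant functions $E:G\to\br$ and $I:G\to\ag$ by
\[
  E(x)=\tfrac12\int_\bt g(T,T),\qquad \<I(x),Z\>=\int_\bt g(T,dU(Z)),\quad Z\in\ag,
\]
where the integrands are evaluated at $x\exp\theta$.

\begin{proposition}\label{p:torus}
There exist a vector $\omega=X+O(\delta)$, a section $w=O(\delta)$ and a point $x_0\in G$ such that the function $F=E-E(x_0)$ is nonnegative, $F=O(\delta)$, and
\begin{gather}
  |a|\lesssim\sqrt{\delta F}+\delta^{N+1}, \label{eq:a}\\
  |I-I(x_0)|^2\le4F+C\delta^{2N+2}. \label{eq:I}
\end{gather}
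\end{proposition}
\begin{proof}
We first treat $\omega$ as a parameter in the closed unit ball $B \subset \ag$ centred at $X$. The map $\cA:w\mapsto a$ is a nonlinear differential operator of the second order on sections. For $g=g_0$ it vanishes at $w=0$, and its linearisation there is $\partial_\omega^2+R_0(\cdot,\omega)\omega$. Therefore for our metrics and any $w=O(\delta)$ we have $\cA(w)=O(\delta)$, and the linearisation of $\cA$ at $w$ differs from $\partial_\omega^2+R_0(\cdot,\omega)\omega$ by an operator with coefficients $O(\delta)$. Define
\[
  w_0=0,\qquad \rho_j=(1-\Pi)\cA(w_j),\qquad w_{j+1}=w_j-J^{-1}\rho_j .
\]
By induction, $w_j$ and $\rho_j$ are $O(\delta)$ as functions on $B\times G$. Moreover,
\[
  \rho_{j+1}=(1-\Pi)\big(\cA(w_{j+1})-\cA(w_j)-J(w_{j+1}-w_j)\big).
\]
So for any choice of the parameter with $\omega=X+O(\delta)$, we get $\rho_j=O(\delta^{j+1})$ on $G$. We take $w=w_N$.

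The function $f(\omega,x)=E(\omega,x)-\<X,\omega\>$ on $B\times G$ satisfies
\begin{equation}\label{eq:f}
  f=\tfrac12|\omega-X|^2-\tfrac12|X|^2+O(\delta).
\end{equation}
From now on, let $(\omega,x_0)$ be a point where $f$ attains its minimum. By~\eqref{eq:f}, $\omega$ is an interior point of $B$, and the vanishing of the gradient gives $\omega=X+O(\delta)$. Then $F\ge0$, $F=O(\delta)$ and $(1-\Pi)a=O(\delta^{N+1})$. Applying~\eqref{eq:glaeser} along one-parameter subgroups, we get $|dF|\lesssim\sqrt{\delta F}$.

For $\zeta\in\ag\oplus\n$, the variation of the torus given by $x\exp(\tau\zeta)$ has the variation field
\begin{equation}\label{eq:W}
  W_{x,\zeta}(\theta)=\tfrac{d}{d\tau}\big|_{\tau=0}\,U(x\exp(\tau\zeta)\exp\theta)=K_\zeta(\theta)+O(\delta).
\end{equation}
Integration by parts gives $\partial_\zeta F(x)=-\int_\bt g(a,W_{x,\zeta})$. The functions $K_\zeta$ span the finite-dimensional space $\cR$, and so $\max_{xA}|\Pi a|\lesssim|dF(x)|+\delta\max_{xA}|a|$. Adding the estimate for $(1-\Pi)a$ and absorbing the last term, we obtain~\eqref{eq:a}.

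Let $p(x)\in\ag$ be the gradient of $f$ in the first variable at $(\omega,x)$. Then $p(x_0)=0$ and $p=O(\delta)$. By minimality, \eqref{eq:f} and Taylor's formula,
\[
  0\le f(\omega-p(x),x)-f(\omega,x_0)\le F(x)-\tfrac12(1-C\delta)|p(x)|^2 .
\]
On the other hand, $\<p(x),Z\>=\<I(x)-X,Z\>-\int_\bt g(a,U'_Z)$, where $U'_Z=O(\delta)$ is the derivative of $U$ with respect to the parameter $\omega$ in the direction $Z$. Subtracting the same identity at $x_0$ and using~\eqref{eq:a}, we find $|I-I(x_0)|\le(\sqrt2+C\sqrt\delta)\sqrt F+C\delta^{N+1}$. This implies~\eqref{eq:I}.
\end{proof}

\subsection{Moving the torus}
\label{ss:move}

We keep $\omega$, $U$ and $x_0$ from Proposition~\ref{p:torus}, and choose $Y\in\{Y_2,\dots,Y_r\}$. A curve $x(y)$ in $G$ defines a family of tori $u(\theta,y)=U(x(y)\exp\theta)$. Along $u$ we have the vector fields
\[
  T=\partial_\omega u,\quad V=\partial_yu,\qquad a=\nabla_\omega T,\quad \beta=\nabla_\omega V=\nabla_yT,\quad c=\nabla_yV .
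\]
We view them as twisted functions of $\theta$ depending on the parameter $y$.

\begin{proposition}\label{p:move}
There is a curve $x(y)$, defined on any given bounded interval when $n$ is large, such that $x(0)=x_0$, $x^{-1}\dot x=Y+O(\delta)$, and
\begin{gather}
  \Pi_1\beta=0,\qquad \Pi_0c=0, \label{eq:gauge}\\
  (\partial_y-\partial_Y)^m\beta=O(\delta^{m/2})\quad\text{for every } m\ge1. \label{eq:slow}
\end{gather}
\end{proposition}
\begin{proof}
For $x\in G$ consider the linear map $\zeta\mapsto\Pi_1\nabla_\omega W_{x,\zeta}$ from $\ag\oplus\n$ to $\cR_1$. By~\eqref{eq:frame} and~\eqref{eq:W}, it differs by $O(\delta)$ from the map $\zeta\mapsto\partial_XK_\zeta$, which is zero on $\ag$ and bijective on $\n$. Hence its kernel is the graph of a linear map $\lambda(x):\ag\to\n$, and $\lambda=O(\delta)$ on $G$.

For $Z\in\ag$, let $\widetilde Z$ be the vector field on $G$ whose value at $x$ is the left translate of $Z+\lambda(x)Z$. The right translation by $\exp\theta'$ replaces $(x,\zeta)$ by $(x\exp\theta',\Ad(\exp(-\theta'))\zeta)$. This preserves $\ag\oplus\n$ and the $\ag$-component of $\zeta$, and shifts the argument of $W_{x,\zeta}$ by $\theta'$. So by uniqueness, $\widetilde Z$ is right $A$-invariant. The section $V_Z=dU(\widetilde Z)$ is linear in $Z$ and satisfies
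\[
  V_Z=Z+O(\delta),\qquad \Pi_1\nabla_\omega V_Z=0,\qquad \nabla_{\widetilde Z}V_Z=O(\delta).
\]
It follows that there is a unique vector $q=q(x,Z)\in\ag$ such that $\Pi_0(\nabla_{\widetilde Z}V_Z+V_q)=0$ on the coset $xA$. It is smooth, $A$-invariant in $x$ and quadratic in $Z$, and $q=O(\delta)$.

Let $(x(y),Z(y))$ be the solution of
\[
  \dot x=\widetilde Z(x),\qquad \dot Z=q(x,Z),\qquad x(0)=x_0,\quad Z(0)=Y .
\]
On any bounded interval it exists for large $n$, and both $Z(y)$ and $x^{-1}\dot x$ are $Y+O(\delta)$. By $A$-invariance, $V$ and $c$ are the values of $V_Z$ and of $\nabla_{\widetilde Z}V_Z+V_{\dot Z}$ at $x(y)\exp\theta$, with $Z=Z(y)$. This proves~\eqref{eq:gauge}.

Next, $\beta(\theta,y)=\cB(x(y)\exp\theta,Z(y))$, where $\cB(x,Z)=(\nabla_\omega V_Z)(x)$. On any function composed with the map $(\theta,y)\mapsto(x(y)\exp\theta,Z(y))$, the operator $\partial_y-\partial_Y$ acts as the vector field $\cD=(\widetilde Z-Y,\,q)$ on $G\times\ag$. Substitute $Z=Y+\sqrt\delta\,v$. In the variables $(x,v)$ we have $\cB=O(1)$ and
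\[
  \cD=\big(\sqrt\delta\,v+\lambda(x)Z,\ q/\sqrt\delta\,\big)=O(\sqrt\delta).
\]
Therefore $\cD^m\cB=O(\delta^{m/2})$. As $v(y)=O(\sqrt\delta)$ along our solution, \eqref{eq:slow} follows.
\end{proof}

For this curve, \eqref{eq:frame} gives the following relations in the variables $(\theta,y)$:
\begin{equation}\label{eq:uframe}
  T=X+O(\delta),\quad V=Y+O(\delta),\quad \nabla_\omega=\partial_X+O(\delta),\quad \nabla_y=\partial_y+O(\delta).
\end{equation}
In the last two, $O(\delta)$ stands for a differential operator of order at most one with coefficients $O(\delta)$. In particular, $a$, $\beta$ and $c$ are $O(\delta)$.

\section{Commuting triples and the Proofs of Theorems~\ref{t:est} and~\ref{t:an}}
\label{s:proofs}

\subsection{The curvature tensor on commuting triples}
\label{ss:curv}

We continue with the notation of Subsection~\ref{ss:move}, and now use the assumption $\sec_g\ge0$. Put
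\[
  P=R(V,T)T,\qquad Q=R(T,V)V,\qquad s=g(P,V)=g(Q,T)\ge0 .
\]
Note that $s=O(\delta)$. For a root $\alpha \in \Sigma^+$ we abbreviate $\mu=\alpha(X)\ne0$ and $\eta=\alpha(Y)$.

Assertion~\eqref{it:fact} below is our counterpart of the factorisation in~\cite[Propositions~2 and~3]{NN}. It says that $P=[X,\Omega]$ and $Q=-[Y,\Omega]$ for one and the same $\Omega\in\h$, up to an error which is small compared to $\sqrt s$.

\begin{proposition}\label{p:curv}
We have $|P|+|Q|\lesssim\sqrt s$, and the following estimates hold.
\begin{enumerate}[label=\emph{(\alph*)},ref=\alph*]
\item\label{it:fact} $|P^0|+|Q^0|\lesssim\sqrt{\delta s}$, and $|\eta P^\alpha+\mu Q^\alpha|\lesssim\sqrt{\delta s}$ for all $\alpha\in\Sigma^+$.
\item\label{it:low} $\sum_{\alpha\in\Sigma^+}\alpha(X)^{-2}|P^\alpha|^2\le(1+C\delta)s$.
\item\label{it:bianchi} $|(\nabla_VR)(V,T)T+(\nabla_TR)(T,V)V|\lesssim\sqrt{\delta s}$.
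\end{enumerate}
\end{proposition}
\begin{proof}
For every tangent vector $W$, the symmetric form $S_W(\nu,\nu')=g(R(\nu,W)W,\nu')$ is positive semidefinite. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
  g(P,\nu)^2\le s\,S_T(\nu,\nu),\qquad g(Q,\nu)^2\le s\,S_V(\nu,\nu).
\end{equation}
This gives $|P|+|Q|\lesssim\sqrt s$. Consequently, replacing $g$ by $\<\cdot,\cdot\>$ in $g(P,\nu)$ or in $g(Q,\nu)$ produces an error of at most $C\delta\sqrt s\,|\nu|$.

\eqref{it:fact} A unit vector $\nu\in\ag$ commutes with $X$ and $Y$. So $S_T(\nu,\nu)$ and $S_V(\nu,\nu)$ are at most $C\delta$, and the first claim follows from~\eqref{eq:CS}. Now let $\nu\in\m_\alpha$ be a unit vector. The vector $\mu Y-\eta X\in\ker\alpha$ commutes with both $X$ and $\nu$. For $W=\mu V-\eta T$ we therefore have $S_W(\nu,\nu)\lesssim\delta$. Moreover,
\[
  S_W(T,T)=\mu^2s,\qquad S_W(T,\nu)=\mu\,g(\eta P+\mu Q,\nu).
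\]
The Cauchy--Schwarz inequality for $S_W$ gives the second claim.

\eqref{it:low} Take $\nu=\sum_{\alpha\in\Sigma^+}\alpha(X)^{-2}P^\alpha$, so that $|\nu|\lesssim\sqrt s$. By~\eqref{eq:R0},
\[
  0\le S_T(V-\nu,V-\nu)=s-2g(P,\nu)+S_T(\nu,\nu)\le s-\sum_{\alpha\in\Sigma^+}\alpha(X)^{-2}|P^\alpha|^2+C\delta s .
\]

\eqref{it:bianchi} Extend $T$ and $V$ as parallel fields along the complete geodesic of $g$ with a unit initial velocity $\nu$. The function $g(R(V,T)T,V)$ along this geodesic is nonnegative. Its second derivative is bounded by $C\delta$, as the curvature tensor of $g_0$ is parallel. So~\eqref{eq:glaeser} gives $|g((\nabla_\nu R)(V,T)T,V)|\lesssim\sqrt{\delta s}$. It remains to note that by the second Bianchi identity,
\[
  g((\nabla_\nu R)(V,T)T,V)=g\big((\nabla_VR)(V,T)T+(\nabla_TR)(T,V)V,\ \nu\big). \qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{t:est}}
\label{ss:proofest}

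We write $F(y)$ and $I(y)$ for $F(x(y))$ and $I(x(y))$. The inductive step is as follows.

\begin{proposition}\label{p:step}
Let $\frac12\le\ell\le N$ and suppose that
\begin{equation}\label{eq:hyp}
  \beta,\,c\prec\delta^\ell,\qquad s,\,F\prec\delta^{2\ell}.
\end{equation}
Then~\eqref{eq:hyp} also holds with $\ell$ replaced by $\ell+\frac14$.
\end{proposition}
\begin{proof}
We write $\phi\equiv\psi$ if $\phi-\psi\prec\delta^{\ell+1/2}$. Such congruences can be differentiated, acted upon by multipliers, and integrated in $y$ starting from $0$. The letter $e$ denotes various functions of $y$ with $e\prec\delta^{2\ell+1/2}$.

From~\eqref{eq:a}, Proposition~\ref{p:curv} and Lemma~\ref{l:interp} we get $P,Q\prec\delta^\ell$ and
\begin{gather}
  a\equiv0,\qquad P^0\equiv Q^0\equiv0,\qquad \eta P^\alpha+\mu Q^\alpha\equiv0, \label{eq:c1}\\
  (\nabla_VR)(V,T)T+(\nabla_TR)(T,V)V\equiv0. \label{eq:c2}
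\end{gather}
In any term which contains one of $a,\beta,c,P,Q$ as a factor, the $O(\delta)$-corrections in~\eqref{eq:frame} and~\eqref{eq:uframe} can be dropped without changing the congruence class.

\smallskip
\emph{Step 1: a transport equation.} By the definition of the curvature tensor, $\nabla_ya=\nabla_\omega\beta+P$ and $\nabla_\omega c=\nabla_y\beta+Q$. Hence
\begin{equation}\label{eq:cod}
  P\equiv-\partial_X\beta,\qquad \partial_Xc\equiv\partial_y\beta+Q .
\end{equation}
Differentiating the definitions of $P$ and $Q$, we obtain
\begin{align*}
  \nabla_yP&=(\nabla_VR)(V,T)T+R(c,T)T+R(V,\beta)T+R(V,T)\beta,\\
  \nabla_\omega Q&=(\nabla_TR)(T,V)V+R(a,V)V+R(T,\beta)V+R(T,V)\beta .
\end{align*}
We add these equations and use~\eqref{eq:c1}, \eqref{eq:c2} and~\eqref{eq:R0}. For $\alpha\in\Sigma^+$ this gives
\begin{equation}\label{eq:bi}
  \partial_yP^\alpha+\partial_XQ^\alpha\equiv\mu^2c^\alpha-2\mu\eta\,\beta^\alpha .
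\end{equation}
By~\eqref{eq:c1} and~\eqref{eq:cod},
\[
  P^\alpha\equiv-\partial_X\beta^\alpha,\qquad Q^\alpha\equiv\tfrac\eta\mu\,\partial_X\beta^\alpha,\qquad \partial_Xc^\alpha\equiv\partial_y\beta^\alpha+\tfrac\eta\mu\,\partial_X\beta^\alpha .
\]
Applying $\partial_X$ to~\eqref{eq:bi} and substituting these expressions, we arrive at
\[
  (\partial_X^2+\mu^2)\big(\partial_y-\tfrac\eta\mu\,\partial_X\big)\beta^\alpha\equiv0 .
\]
The first factor is the operator $J$. By~\eqref{eq:gauge}, $\beta^\alpha$ has no resonant terms for any $y$. So we can apply $J^{-1}$ and get
\begin{equation}\label{eq:transport}
  \partial_y\beta^\alpha\equiv\tfrac\eta\mu\,\partial_X\beta^\alpha .
\end{equation}

\smallskip
\emph{Step 2: the frequencies of $\beta$.} Put $Y_\alpha=Y-\frac\eta\mu X$. Equation~\eqref{eq:transport} says that $(\partial_y-\partial_Y)\beta^\alpha\equiv-\partial_{Y_\alpha}\beta^\alpha$. Iterating it $m\ge2\ell+1$ times and using~\eqref{eq:slow}, we find $\partial_{Y_\alpha}^m\beta^\alpha\equiv0$. By~\eqref{eq:d2}, the operator $\partial_{Y_\alpha}^m$ is inverted by a multiplier on the frequencies outside $\br\alpha$. Therefore $\beta^\alpha\equiv\widehat\beta^\alpha$, where $\widehat\beta^\alpha$ is the sum of the terms of $\beta^\alpha$ with frequencies in $\br\alpha$.

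By Lemma~\ref{l:odd} and~\eqref{eq:gauge}, these frequencies are among $\pm3\alpha,\pm5\alpha,\dots$. Parseval's identity then gives $\int_\bt|\partial_X\widehat\beta^\alpha|^2\ge9\mu^2\int_\bt|\widehat\beta^\alpha|^2$. Since $P^\alpha\equiv-\partial_X\widehat\beta^\alpha$, and all these functions are $\prec\delta^\ell$, we obtain
\begin{equation}\label{eq:pars}
  9\int_\bt|\beta^\alpha|^2\le\mu^{-2}\int_\bt|P^\alpha|^2+e .
\end{equation}

For the $\ag$-component, \eqref{eq:c1} and~\eqref{eq:cod} give $\partial_X\beta^0\equiv0$, and so $\beta^0\equiv\Pi_0\beta$. Applying $\Pi_0$ to the second congruence in~\eqref{eq:cod}, we get $\partial_y\Pi_0\beta\equiv0$. Thus $\beta^0\equiv b$, where $b\in\ag$ is the value of $\Pi_0\beta$ at $y=0$. Denote $\bar s(y)=\int_\bt s$. Summing~\eqref{eq:pars} over $\alpha$ and using Proposition~\ref{p:curv}\eqref{it:low}, we conclude that
\begin{equation}\label{eq:beta}
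  \int_\bt|\beta|^2\le|b|^2+\tfrac19\,\bar s+e .
\end{equation}

\smallskip
\emph{Step 3: the second variation.} We have $F'=\int_\bt g(\beta,T)$. Using $\nabla_y\beta=\nabla_\omega c-Q$, integrating by parts and applying~\eqref{eq:beta}, we obtain
\[
  F''=\int_\bt\big(g(\beta,\beta)-s-g(a,c)\big)\le|b|^2-\tfrac89\,\bar s+e .
\]
As $x_0$ is a point of minimum, $F(0)=F'(0)=0$. Hence
\begin{equation}\label{eq:upper}
  F(y)+\tfrac89\int_0^y(y-\tau)\,\bar s(\tau)\,d\tau\le\tfrac12y^2|b|^2+e .
\end{equation}
Note that the integral is nonnegative for either sign of $y$.

To estimate $b$ we differentiate $I$. For $Z\in\ag$, two integrations by parts and the identity $\nabla_ZT=\nabla_\omega\partial_Zu$ give
\[
  \int_\bt g(T,\nabla_ZV)=-\int_\bt g(\nabla_\omega\partial_Zu,V)=\int_\bt g(\partial_Zu,\beta).
\]
Since $\partial_Zu=Z+O(\delta)$, it follows that
\[
  \<I'(y),Z\>=\int_\bt\big(g(\beta,\partial_Zu)+g(T,\nabla_ZV)\big)=2\int_\bt g(\beta,\partial_Zu)\equiv2\<b,Z\>.
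\]
So $I(y)-I(0)\equiv2yb$, and~\eqref{eq:I} yields $y^2|b|^2\le F(y)+e$. Substituting this into~\eqref{eq:upper}, we get
\[
  \tfrac12F(y)+\tfrac89\int_0^y(y-\tau)\,\bar s(\tau)\,d\tau\le e .
\]
This holds on every bounded interval, and both $F$ and $s$ are nonnegative. So Lemma~\ref{l:interp} gives $F,s\prec\delta^{2\ell+1/2}$.

Taking $y=1$ in the inequality $y^2|b|^2\le F(y)+e$, we get $b\prec\delta^{\ell+1/4}$. Then $\beta\prec\delta^{\ell+1/4}$ by~\eqref{eq:beta} and Lemma~\ref{l:interp}. Similarly $Q\prec\delta^{\ell+1/4}$, as $|Q|\lesssim\sqrt s$. Now~\eqref{eq:cod} shows that $\partial_Xc\prec\delta^{\ell+1/4}$. By~\eqref{eq:gauge} and Lemma~\ref{l:odd}, the function $c$ has no terms of frequency zero, and therefore $c\prec\delta^{\ell+1/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:main}]
The functions $\beta,c,s$ and $F$ are $O(\delta)$, so~\eqref{eq:hyp} holds for $\ell=\frac12$. After finitely many applications of Proposition~\ref{p:step} we obtain $s\prec\delta^{2N}$, and in particular $s(0,0)\lesssim\delta^N$.

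The point $U(x_0)$ and the vector $T=X+O(\delta)$ at this point do not depend on the choice of $Y$. Taking $Y=Y_2,\dots,Y_r$, we find vectors $V_j=Y_j+O(\delta)$ at $U(x_0)$ such that $S_T(V_j,V_j)\lesssim\delta^N$. The form $S_T$ is positive semidefinite and has $T$ in its kernel. As $X,Y_2,\dots,Y_r$ are linearly independent, the Gram--Schmidt process applied to $T,V_2,\dots,V_r$ has bounded coefficients. It produces the required vectors $e_1,\dots,e_r$.
\end{proof}

Suppose now that Theorem~\ref{t:est} fails for some $N$, which we may take to be an integer. Then for every $n\ge2$ there is a metric $g_n$ such that $\delta_n=\|g_n-g_0\|_{C^n}<1/n$ and $\kappa(g_n)>\delta_n^N$. Here $\delta_n>0$, because $\kappa(g_0)=0$. The metrics $g_n$ are positively curved, and $g_n=g_0+O(\delta_n)$ in the sense of Subsection~\ref{ss:orders}. Proposition~\ref{p:main} with $N+1$ in place of $N$ gives $\kappa(g_n)\lesssim\delta_n^{N+1}$. This is a contradiction, and Theorem~\ref{t:est} is proved.

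\subsection{Proof of Theorem~\ref{t:an}}
\label{ss:proofan}

For a smooth family $g_t$ with any finite number of parameters and for every $k$, we have $\|g_t-g_0\|_{C^k}\le C_k|t|$ near $t=0$. So by Theorem~\ref{t:est}, for every $N$ there is a constant $C_N$ such that
\begin{equation}\label{eq:flat}
  \kappa(g_t)\le C_N|t|^N\quad\text{for all small } t .
\end{equation}
This proves the first assertion.

Suppose that the family is analytic. Then $\sec_{g_t}(\sigma)$ is an analytic function of $t$ and of the point $\sigma$ of the compact Grassmann bundle of $M$. Hence the function $\psi(\tau)=\max_{|t|\le\tau}\kappa(g_t)$ is continuous and subanalytic on a small interval $[0,\tau_0]$, and $\psi(0)=0$. If there were positively curved metrics $g_t$ with $t$ arbitrarily close to $0$, we would have $\psi(\tau)>0$ for all $\tau>0$.

The \L ojasiewicz inequality~\cite[Theorem~6.4]{BM} states that if $\psi$ and $\phi$ are continuous subanalytic functions on a compact subanalytic set and $\psi^{-1}(0)\subset\phi^{-1}(0)$, then $|\psi|\ge\ve|\phi|^m$ for some $\ve,m>0$. With $\phi(\tau)=\tau$ it would give $\psi(\tau)\ge\ve\tau^m$, contrary to~\eqref{eq:flat} with $N>m$. Theorem~\ref{t:an} follows.

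\end{document}
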